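\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{{\mathbb Z}_p}
\def\Q{{\mathbb Q}_p}
\def\Qb{\overline{\mathbb Q}_p}
\def\g{{\rm G}_{\Q}}
\def\GL{{\rm GL}_2(\Q)}
\def\G{\widetilde G}
\def\B{\widetilde B}
\def\T{\widetilde T}
\def\K{\widetilde K}
\def\ZZ{\widetilde Z}
\def\O{{\mathcal O}_E}
\def\R{{\mathcal R}}
\def\M{{\mathcal M}}
\def\V{{\mathbb V}}
\def\val{{\rm val}}
\def\Ind{\operatorname{Ind}}
\def\diag{\operatorname{diag}}
\def\Fil{{\rm Fil}}
\newcommand{\limb}[1]{\big(\varprojlim\nolimits_{\psi}#1\big)^{\rm b}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definit}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\title[$(\varphi,\Gamma)$-modules and metaplectic covers]{Unitary completions and $(\varphi,\Gamma)$-modules for the metaplectic covers of ${\rm GL}_2({\mathbb Q}_p)$}
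\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Aim and contents of the paper}

\subsection{Aim of the paper}
In 2004, Berger and Breuil attached a unitary Banach representation $\Pi(V)$ of $\GL$ to a generic, Frobenius semi-simple, $2$-dimensional crystalline representation $V$ with distinct Hodge-Tate weights. For $V$ irreducible, it is the universal unitary completion of a locally algebraic principal series. Their main theorem (\cite{BB1}, Th.8.1.1) is an isomorphism
$$\limb{D(V)}\simeq \Pi(V)^*,$$
from which they deduce that $\Pi(V)$ is non zero, admissible and topologically irreducible.

We prove that this is the case $n=1$ of a theorem about the $n$-fold metaplectic cover $\G$ of $\GL$. Here $p$ is any prime and $n$ is any divisor of the number of roots of unity in $\Q$. Put
$$d:=[\Q^\times:\Q^{\times n}],$$
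so that $d=n^2$, except that $d=8$ if $p=n=2$. Representations of $\G$ have coefficients in a finite extension $E$ of $\Q$ and are \emph{genuine}: the central subgroup $\mu_n$ acts by a fixed faithful character. The cover splits over $P:=\left(\begin{smallmatrix}1&*\\0&*\end{smallmatrix}\right)$, which contains the unipotent group $N$ and $\tau:=\diag(1,p^{-1})$.

For $\pi$ smooth of finite length and $h\geq 1$, put $\pi_h:=\pi\otimes{\rm Sym}^{h-1}E^2$ (thus $h=k-1$ in the notation of \cite{BB1}). Let $\widehat\pi_h$ be its universal unitary completion. The \emph{slopes} of $\pi$ are the valuations of the eigenvalues of $p\tau$ on the Jacquet module $\pi_N$. If $\pi$ is a principal series and $\pi_h$ has a unitary central character, they have the form $s$ and $h-s$.

\begin{thm}\label{A}
Let $n\geq 1$. Let $\pi$ be an absolutely irreducible smooth principal series of $\G$ such that $\pi_h$ has a unitary central character and $0<s<h$. There is a representation $V$ of $\g$ of dimension $2d$, with Hodge-Tate weights $0$ and $h$ and crystalline over some $\Q(\mu_{p^m})$, and a $P$-equivariant isomorphism
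$$\limb{D(V)}\simeq \widehat\pi_h^{\,*}$$
which is a homeomorphism on bounded sets for the weak topologies. The Banach representation $\widehat\pi_h$ is non zero, admissible and topologically absolutely irreducible.
\end{thm}

The representation $V$ is explicit. Its $\varphi$-module is dual to the Jacquet module of $\pi$, and its Hodge filtration is the space of Whittaker functionals of $\pi$.

Besides principal series, $\G$ has three kinds of irreducible smooth representations. These are the cuspidal ones and the two constituents of the reducible principal series, called \emph{theta} and \emph{special}. We settle non-vanishing and admissibility for all of them.

\begin{thm}\label{B}
Let $n\geq 2$. Let $\pi$ be smooth and absolutely irreducible, and assume that $\pi_h$ has a unitary central character.
\begin{enumerate}
\item If $\pi$ is a principal series, then $\pi_h$ has an invariant norm if and only if $0\leq s\leq h$. In that case $\widehat\pi_h$ is admissible.
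\item If $\pi$ is theta, then $\pi_h$ has an invariant norm if and only if $h=1$ and $p\ne2$. In that case $\widehat\pi_h$ is admissible.
\item If $\pi$ is special, then $\pi_h$ has an invariant norm, and $\widehat\pi_h$ is admissible if and only if $h=1$ and $p\neq 2$.
\item If $\pi$ is cuspidal, then $\pi_h$ has an invariant norm, and $\widehat\pi_h$ is not admissible.
\end{enumerate}
When $\widehat\pi_h$ is non zero and admissible, it is topologically irreducible.
\end{thm}

Theta representations have Whittaker models and positive slopes. Hence, on the covers, Emerton's necessary condition for an invariant norm (\cite{Em}) is not sufficient for generic representations. For $p=2$ it even fails to suffice for smooth ones.

Finally, the isomorphism holds without any locally algebraic vectors. We call a representation of $\g$ \emph{abelian} if its image is commutative.

\begin{thm}\label{C}
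Let $n\geq 2$. To each absolutely irreducible admissible unitary Banach representation $\Pi$ of $\G$ is attached a representation $V$ of $\g$ with
$$0<\dim V\leq 2d.$$
The lifts of the scalar matrices induce isomorphisms from $V$ to twists of $V$, and $V$ together with these isomorphisms determines $\Pi$. If $V$ is abelian, then $\Pi$ is a continuous principal series. Otherwise there is a $P$-equivariant isomorphism
$$\limb{D(V)}\simeq\Pi^*.$$
\end{thm}

The bound $2d$ is optimal, by Th.\ref{A}. As in \cite{BB1}, \S9.2, taking $\tau$-invariants in these isomorphisms gives $H^1_{\rm Iw}(\Q,V)\simeq(\Pi^*)^{\tau=1}$. We do not determine the image of $\Pi\mapsto V$, and we only work over $\Q$.

\subsection{What was known}
For $n=1$, Th.\ref{A} is contained in \cite{BB1}, \cite{BB2} and \cite{Pa2}. The analogue of Th.\ref{C} is then part of the $p$-adic local Langlands correspondence (\cite{Co2}, \cite{Pa4}, \cite{CDP}). Our results are thus new for $n\geq2$. The double cover has been studied in characteristic $p$, for $p$ odd, by Peskin (\cite{Pe}) and Witthaus (\cite{Wi1}, \cite{Wi2}). Witthaus extends Colmez's functor to that setting, and raises the question of a correspondence for Banach representations.

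We borrow several ideas. The passage from distributions to $(\varphi,\Gamma)$-modules is due to Colmez and to Berger and Breuil. We replace their intertwining operator by the map of \S\ref{jac}, which goes back to Casselman's canonical lifting and is used in \cite{Em}. Fourier analysis on $N$ was applied to invariant norms in \cite{KS}. Lem.\ref{borel} develops an argument of \cite{Pa1}, Lem.\ref{embed} adapts the amalgam method of \cite{Pa3}, and Lem.\ref{type} is a variant of the types of \cite{BK}. The combination of density of locally algebraic vectors with polynomial identities, in \S\ref{II}, is the strategy of \cite{CDP}. We do not use any classification of representations modulo $p$.

\subsection{Some notations and contents}
We enlarge $E$ whenever convenient, and follow the conventions of \cite{BB1} for $p$-adic Hodge theory and $(\varphi,\Gamma)$-modules. We use freely the theory of admissible Banach representations (\cite{ST}).

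Let $\B$, $\T$, $\ZZ$, $\K$ be the inverse images in $\G$ of the upper triangular matrices, the diagonal matrices, the scalar matrices and ${\rm GL}_2(\Z)$. Note that $\ZZ$ is not central if $n>1$. Let $w$ be a lift of $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The element
$$[a,b]:=\begin{pmatrix}1&b/a\\0&1/a\end{pmatrix}\in P$$
acts on $\Q$ by $z\mapsto az+b$, and $\tau=[p,0]$. Put $n(b):=[1,b]$ and $\bar n(b):=wn(b)w^{-1}$, and let $N_m$, $\bar N_m$ be the images of $p^m\Z$ under these maps. We identify ${\rm Sym}^{h-1}E^2$ with the polynomials in $z$ of degree $<h$, on which $[a,b]$ acts by $f(z)\mapsto f((z-b)/a)$. We say that the centre of $\G$ \emph{acts integrally} if all its eigenvalues are units.

In \S\ref{filt} we attach a filtered module to $\pi_h$. In \S\ref{I} we prove the isomorphism and admissibility. In \S\ref{modp} we compare subrepresentations on the two sides and finish the proof of Th.\ref{A}. We prove Th.\ref{B} in \S\ref{norms} and Th.\ref{C} in \S\ref{II}.

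\section{Smooth representations and filtered modules}\label{filt}

We recall the smooth representation theory of $\G$. We then describe the linear forms on $\pi_h$ as distributions on $\Q$ subject to conditions at roots of unity. These conditions define the Hodge filtration.

\subsection{The group $\G$ and its principal series}\label{facts}
The group $\G$ is Kubota's cover, that is, the cover of \cite{KP} with twisting parameter $0$. The general theory of smooth representations applies to it. We use the following facts (\cite{KP}, Ch.0 and \S\S I.1--I.3, especially Th.I.2.9 and Th.I.3.5, and \cite{GP} for $p=n=2$).

\smallskip
\noindent(G1) The lifts of $N$ and of $\bar N$ are unique, and generate the inverse image of ${\rm SL}_2(\Q)$. The commutator of lifts of $\diag(a_1,a_2)$ and $\diag(b_1,b_2)$ is the product of Hilbert symbols $(a_1,b_2)(a_2,b_1)$. The subgroup $\T'$ defined by $a_1\in\Q^{\times n}$ is maximal abelian in $\T$, of index $d$. The absolutely irreducible genuine smooth representations of $\T$ have dimension $d$, and are determined by their central characters.

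\smallskip
In particular each $\xi\in\ZZ$ defines a character $\eta_\xi:P/N\to\mu_n$ by $\xi g\xi^{-1}=\eta_\xi(g)g$.

Let $\rho$ be a finite dimensional smooth representation of $\T$, and let $\Ind\rho$ be its unnormalized parabolic induction. The Bruhat decomposition gives a $\B$-equivariant exact sequence
\begin{equation}\label{bruhat}
0\to C_c^\infty(\Q,\rho^w)\to\Ind\rho\to\rho\to0.
\end{equation}
Hence $(\Ind\rho)_N$ has dimension $2\dim\rho$. The Whittaker functionals for a given non trivial character of $N$ form a space of dimension $\dim\rho$, and are determined by their restrictions to $C_c^\infty(\Q,\rho^w)$.

If $\rho$ is absolutely irreducible, we call $\Ind\rho$ a \emph{principal series}. Its slopes are the valuations of the eigenvalues of $\rho^w(\tau)$ and of $p\rho(\tau)$. Each occurs $d$ times, and we call the first the \emph{open slope}. Since $w\tau w^{-1}\tau$ lifts the scalar $p^{-1}$, their sum is $h$ if the centre acts integrally on $(\Ind\rho)_h$.

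\smallskip
\noindent(G2) A principal series is reducible exactly when the normalized inducing character on the elements $\diag(a^n,a^{-n})$ is $|a|^{\pm1}$. It then has two constituents, a theta and a special representation. Each is a quotient of a principal series, and has an absolutely irreducible Jacquet module. The slope of the theta representation exceeds that of the special one by $1/n$. The space of Whittaker functionals of the theta representation has dimension $n(n-1)/2$ if $p\nmid n$, and dimension $1$ if $p=n=2$.

\begin{lem}\label{model}
Let $\pi$ be an absolutely irreducible principal series and $\rho'$ an irreducible quotient of $\pi_N$. Then the natural map $\pi\to\Ind\rho'$ is an isomorphism. In particular, either slope of $\pi$ can be made the open one.
\end{lem}
\begin{proof}
The map is injective. By dimensions it is bijective on coinvariants for every character of $N$, so its cokernel is zero.
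\end{proof}

\subsection{Recovering a representation from its Jacquet module}\label{jac}
Let $\pi$ be a smooth representation of $P$ with $\dim\pi_N<\infty$. Let $J$ be the space $\pi_N$, with the action of $[a,b]$ multiplied by $|a|^{-1}$. The slopes are the valuations of the eigenvalues of $\tau$ on $J$.

Let $e_m$ be the projector onto $\pi^{N_m}$. The surjection $\pi^{N_0}\to\pi_N$ carries $e_0\tau$ to $\tau$. As $(e_0\tau)^j=\tau^je_{-j}$, its kernel consists of the vectors killed by a power of $e_0\tau$. By Fitting's lemma it has a unique section $c_0$ with $e_0\tau c_0=c_0\tau$. Put $c_m:=\tau^mc_0\tau^{-m}:\pi_N\to\pi^{N_m}$. Then $e_mc_{m+1}=c_m$, so we can define
$$\Phi:C_c^\infty(\Q,J)\to\pi,\qquad \Phi(f):=\int_{\Q}n(z)\,c_m(f(z))\,dz\quad(m\gg0).$$
By the uniqueness of $c_0$, the map $\Phi$ is $P$-equivariant and functorial in $\pi$. It commutes with $\ZZ$ if $\pi$ is a representation of $\B$. It is bijective on $N$-coinvariants, and it is the identity when $\pi$ is itself of the form $C_c^\infty(\Q,J)$.

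\begin{lem}\label{onto}
1) If $\pi$ is a quotient of some $\Ind\rho$, then $\Phi$ is surjective.\\
2) (Emerton) If $\pi_h$ has a $P$-invariant norm, then the slopes of $\pi$ are $\geq0$.
\end{lem}
\begin{proof}
1) By functoriality and (\ref{bruhat}), the cokernel of $\Phi$ is a quotient of $\rho$. So $N$ acts trivially on it, and it has no coinvariants.

2) Let $0\neq u\in J$ with $\tau u=\alpha u$. The vector $v:=\Phi({\bf 1}_{\Z}u)\otimes1\in\pi_h$ is non zero and satisfies $\alpha v=\sum_{b=0}^{p-1}n(b)\tau v$. Hence $|\alpha|\leq1$.
\end{proof}

From now on assume that $\Phi$ is surjective, and put $D_\pi:=J^*$. Let ${\rm LPol}$ be the space of compactly supported functions on $\Q$ that are locally polynomial of degree $<h$. Then $\pi_h$ is a quotient of ${\rm LPol}\otimes J$. A linear form on $\pi_h$ is therefore a $D_\pi$-valued distribution on ${\rm LPol}$.

Let $\chi:\Q\to\Qb^\times$ be a non trivial smooth character. Let $\ell:\pi\to\Qb$ be $E$-linear with $\ell(n(b)v)=\chi(b)^{-1}\ell(v)$. Then $\ell\circ c_m\in D_\pi\otimes_E\Qb$ is independent of $m\gg0$, and
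\begin{equation}\label{whit}
\ell(\Phi(f))=(\ell\circ c_m)\Big(\int_{\Q}f(z)\chi(z)^{-1}dz\Big).
\end{equation}
Thus $\ell\mapsto\ell\circ c_m$ is injective. Denote its image by $L_\chi$. We have
\begin{equation}\label{equiv}
[a,0]\,L_{\chi(a\,\cdot)}=L_\chi .
\end{equation}
Fix $m_0\geq1$ such that $[1+p^{m_0}\Z,0]$ acts trivially on $J$.

\begin{lem}\label{kernel}
Fix $m_1\geq m_0$. A $D_\pi$-valued distribution $\mu$ on ${\rm LPol}$ comes from a linear form on $\pi_h$ if and only if
$$\int_{p^{-i}\Z}z^j\chi(z)\mu(z)\in L_\chi$$
for all $i\geq0$, all $0\le j<h$ and all $\chi$ whose restriction to $p^{-i}\Z$ has order $\geq p^{m_1}$.
\end{lem}
\begin{proof}
Extend scalars to $\Qb$. A vector in a smooth representation of $N$ is zero if it vanishes in the coinvariants for every character. By (\ref{whit}), $f\in\ker\Phi$ if and only if its Fourier transform vanishes at the trivial character and lies in $L_\chi^\perp$ at each $\chi\ne1$.

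For $(i,\chi)$ as in the statement, the characters agreeing with $\chi$ on $p^{-i}\Z$ form a ball. They have the form $\chi(a\,\cdot)$ with $a\in1+p^{m_1}\Z$, so $L_{\chi'}$ is constant on this ball by (\ref{equiv}). Every compact open set of non trivial characters is a disjoint union of such balls, which can be taken arbitrarily small. Hence $\ker\Phi$ is spanned by the functions ${\bf 1}_{p^{-i}\Z}\,\chi\otimes u$ with $u\in L_\chi^\perp$. Multiplying by the $z^j$ gives the lemma.
\end{proof}

\subsection{The filtered module $D_\pi$}
Let $F_m:=\Q(\mu_{p^m})$, and let $\chi_0:\Q/\Z\to F_\infty^\times$ be defined by a compatible system of primitive roots of unity $\zeta_{p^m}=\chi_0(p^{-m})$. The construction of $L_{\chi}$, applied to $\chi_0$ with coefficients in $F_\infty\otimes_{\Q}E$, gives a free submodule $L$ of $F_\infty\otimes_{\Q}D_\pi$.

Let $\varphi$ act on $D_\pi$ by $\tau$, and let $a\in\Z^\times\simeq\Gamma$ act by $[a,0]$. By (\ref{equiv}), $L$ is stable under the diagonal action of $\Gamma$. In particular it is defined over $F_{m_0}$. We make $D_\pi$ a filtered $(\varphi,{\rm Gal}(F_{m_0}/\Q))$-module by setting
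$$\Fil^i:=F_{m_0}\otimes D_\pi\ \ (i\leq-h),\qquad \Fil^i:=L\ \ (-h<i\leq0),\qquad \Fil^i:=0\ \ (i>0).$$
For a subobject $D'$ put $\deg D':=t_N(D')-t_H(D')$. If $D'=(J/J')^*$, then
\begin{equation}\label{deg}
\deg D'=h\big(\dim D'-{\rm rk}\,(L\cap(F_\infty\otimes D'))\big)-(\text{sum of the slopes of }J/J').
\end{equation}
The module $D_\pi$ is weakly admissible if and only if it has degree $0$ and is semistable in the sense of Harder and Narasimhan.

An element of $\ZZ$ preserves $L$, and commutes with $\varphi$ and $\Gamma$ up to roots of unity. It therefore permutes the subobjects and preserves their degrees. Hence \emph{the Harder-Narasimhan filtration is stable under $\T$}.

\begin{prop}\label{wa}
Assume that $\pi$ is an absolutely irreducible representation of $\G$ and that $\pi_h$ has a unitary central character.\\
1) If $\pi$ is a principal series with $0<s<h$, then $D_\pi$ is weakly admissible. Its non zero proper $\T$-stable subspaces have positive degree.\\
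2) If $\pi$ is theta (resp.\ special), then $D_\pi$ is semistable of degree $d\delta$ (resp.\ $-d\delta$), where
$$\delta:=\frac{h-1}{2n}\ \text{ if }p\nmid n,\qquad \delta:=\frac{3h-2}{8}\ \text{ if }p=n=2.$$
\end{prop}
\begin{proof}
1) We have $\deg D_\pi=hd-ds-d(h-s)=0$. Let $J'$ be a non zero proper $\T$-stable subspace of $J$. By Lem.\ref{model}, $\Phi(C_c^\infty(\Q,J'))$ is the left term of (\ref{bruhat}) in some realization of $\pi$. So no non zero element of $L$ kills $J'$. By (\ref{deg}), the degree of $(J/J')^*$ is $ds$ or $d(h-s)$, which is positive. The Harder-Narasimhan filtration is therefore trivial.

2) Here $D_\pi$ is irreducible under $\T$, hence semistable. The slope is $(h+1/n)/2$ for the theta representation and $(h-1/n)/2$ for the special one. The dimensions of their Whittaker spaces add up to $d$. The degrees follow from (G2) and (\ref{deg}).
\end{proof}

For $n=1$ and $\pi_h$ the representation $\pi(\alpha)$ of \cite{BB1}, \S7.2, the eigenvalues of $\varphi$ are $\alpha^{-1}$ and $\beta^{-1}$, and $L$ is a line distinct from the two eigenlines. So $D_\pi$ is the module $D(\alpha,\beta)$ of \cite{BB1}, \S7.1.

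\section{Representations of $\G$ and $(\varphi,\Gamma)$-modules I}\label{I}

We first describe the bounded linear forms on $\pi_h$ by a $(\varphi,\Gamma)$-module over the Robba ring, which need not be \'etale. When it is \'etale, we obtain the isomorphism of Th.\ref{A} and the admissibility of $\widehat\pi_h$.

\subsection{Bounded linear forms and the Robba ring}\label{robba}
Let $\R^r$ be the Fr\'echet algebra of Laurent series over $E$ converging on $0<\val(X)\leq r$. Let $\R$ be the union of the $\R^r$, and $\R^+$ its subring of power series. For $m$ large, define
$$\iota_m:\R^r\otimes D_\pi\to F_m[[t]]\otimes_{\Q} D_\pi,\qquad f\otimes e\mapsto f(\zeta_{p^m}\exp(t/p^m)-1)\otimes\tau^{-m}e.$$
For $r$ small, let $\M^r$ be the set of $y\in\R^r\otimes D_\pi$ such that
$$\iota_m(y)\in L[[t]]+t^hF_m[[t]]\otimes D_\pi\quad\text{whenever }\val(\zeta_{p^m}-1)\leq r.$$
Put $\M:=\bigcup_r\M^r$. By \cite{Be}, Th.A, B and C, $\M$ is a $(\varphi,\Gamma)$-module over $\R$. If $D_\pi$ is weakly admissible, it is the filtered module of a representation $V$, and $\M=\R\otimes D^\dagger(V)$.

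For any $(\varphi,\Gamma)$-module, $P$ acts on the sequences $x=(x_i)_{i\geq0}$ with $\psi(x_{i+1})=x_i$. The element $\tau^{-1}$ acts by $\psi$, the group $[\Z^\times,0]$ acts by $\Gamma$, and $(n(b)x)_i=(1+X)^{bp^i}x_i$ for $i\gg0$.

\begin{definit}
Let $\limb{\M}$ be the space of sequences $x$ such that $\{(gx)_0\mid g\in P\}$ is a bounded subset of some $\M^r$. A linear form $\mu$ on $\pi_h$ is \emph{bounded} if $\mu(Pv)$ is bounded for each $v\in\pi_h$.
\end{definit}

\begin{prop}\label{amice}
Let $\pi$ be a smooth representation of $P$ with $\dim \pi_N<\infty$, with $\Phi$ surjective, and with all slopes in the open interval $(0,h)$. Then the Amice transform is a $P$-equivariant bijection from the space of bounded linear forms on $\pi_h$ onto $\limb{\M}$.
\end{prop}
\begin{proof}
The formula
$$x_i=(1\otimes\tau^i)\int_{p^{-i}\Z}(1+X)^{p^iz}\mu(z)$$
identifies the $D_\pi$-valued locally analytic distributions on $\Q$ with $\varprojlim_\psi(\R^+\otimes D_\pi)$, compatibly with $P$. We have
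$$\iota_m(x_i)=\sum_{j\geq0}\frac{(p^{i-m}t)^j}{j!}\,\tau^{i-m}\int_{p^{-i}\Z}z^j\chi_0(p^{i-m}z)\mu(z).$$
Use (\ref{equiv}), Lem.\ref{kernel} and the fact that characters with the same kernel are conjugate over $\Q$. We find that, for small $r$, all the $x_i$ lie in $\M^r$ if and only if the restriction of $\mu$ to ${\rm LPol}$ comes from $\pi_h$.

Choose $\kappa<h$ greater than all the slopes. Then $\|\tau^{-m}\|=O(p^{m\kappa})$ on $J$ for $m\geq0$. Moreover
\begin{equation}\label{ball}
{\bf 1}_{b+p^m\Z}\Big(\frac{z-b}{p^m}\Big)^j\otimes u=[p^m,b]\big({\bf 1}_{\Z}z^j\otimes\tau^{-m}u\big).
\end{equation}
Let $\mu$ be a bounded linear form. By (\ref{ball}), the restrictions to $\Z$ of the $g\mu$, for $g\in P$, satisfy the Amice-V\'elu condition of order $\kappa$ with a common constant. Since $\kappa<h$, they extend uniquely to tempered distributions of order $\kappa$, and the extensions form a bounded family (\cite{BB1}, \S6.2). By uniqueness they are the restrictions of the translates of one locally analytic distribution on $\Q$. Its Amice transform lies in $\limb{\M}$.

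Conversely, let $x\in\limb{\M}$. Let $x_i^-$ be the part of $x_i\in\R^r\otimes D_\pi$ that involves negative powers of $X$. The coefficients of the $x_i^-$ are uniformly bounded. On $\R$, the operator $\psi$ respects this decomposition, and preserves the integrality of the coefficients of the negative part (\cite{BB1}, \S4.4). Thus
$$x_i^-=(\psi^j\otimes\tau^{-j})(x_{i+j}^-).$$
As the slopes are positive, $\tau^{-j}$ tends to $0$ on $D_\pi$. Hence $x_i^-=0$, and $x$ comes from a locally analytic distribution $\mu$.

The moments $\int_{\Z}z^j(g\mu)(z)$ are bounded uniformly in $g\in P$ and $j\geq0$. So $\mu$ restricts to a bounded linear form on $\pi_h$. By (\ref{ball}) it has order $\kappa$ on each compact open set, so it is the extension constructed above.
\end{proof}

\subsection{The \'etale case}
For a finitely generated $\O$-module $\Lambda$ with a continuous action of $\g$, put $S(\Lambda):=\limb{D(\Lambda)}$. Here, as in \cite{BB1}, the sequences are bounded for the weak topology. Since $X$ and its images under powers of $\varphi$ act injectively on $D(\Lambda)$, we have $S(\Lambda)^N=0$. We need the following results of Colmez (\cite{Co1}, \S\S II.4, II.5 and III.3, where $S(\Lambda)$ is denoted by $D^\sharp\boxtimes\Q$).

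\begin{thm}[Colmez]\label{colmez}
1) The functor $S$ is exact. The module $S(\Lambda)=\varprojlim S(\Lambda/p^m)$ is compact, and is non zero if $\Lambda\neq0$.\\
2) Let $\Lambda$ be finite. The terms of all the sequences in $S(\Lambda)$ lie in one finitely generated $\O[[X]]$-module. Every closed $P$-stable submodule of $S(\Lambda)$ has finite index in $S(\Lambda')$, for some subrepresentation $\Lambda'\subset\Lambda$.\\
3) If $\Lambda[1/p]$ has no non zero abelian quotient, then the largest Hausdorff quotient of $S(\Lambda)$ with trivial action of $N$ (Colmez's $D^\sharp/D^\natural$) is finite.
\end{thm}

\begin{prop}\label{compare}
1) Assume that $D_\pi$ is weakly admissible, and let $\Lambda$ be a stable lattice in $V$. Then $\limb{\M}=\limb{D(V)}$, and the maps $x\mapsto x_i$ from $S(\Lambda)$ to $\M^r$ are continuous for small $r$.\\
2) If $D_\pi$ is semistable of positive degree, then $\limb{\M}=0$.
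\end{prop}
\begin{proof}
1) A basis of $D^\dagger(\Lambda)$ is a basis of $D(\Lambda)$, and of $\M^r$ for a small $r<1/(p-1)$. Put $\nu_\epsilon(\sum a_kX^k):=\inf_k(\val(a_k)+\epsilon k)$, and extend $\nu_\epsilon$ to vectors and matrices by taking the minimum over the coordinates. For series with integral coefficients we have
\begin{equation}\label{convex}
\nu_{\epsilon'}\geq(\epsilon'/\epsilon)\,\nu_\epsilon\qquad(\epsilon'\leq\epsilon).
\end{equation}
So the matrix of $\varphi$ and its inverse satisfy $\nu_\epsilon\geq-c\epsilon$ for $\epsilon\leq r$, with a constant $c\geq0$. On scalars, $\nu_{\epsilon/p}(\varphi f)=\nu_\epsilon(f)$ and $\nu_{p\epsilon}(\psi f)\geq\nu_\epsilon(f)-1$. We deduce
\begin{align}
\nu_{r/p^j}(\varphi^jy)&\geq\nu_r(y)-cr&&(y\in\M^r),\label{phi}\\
\nu_r(\psi y)&\geq(\nu_r(y)-cr-1)/p&&(y\in\M^r\cap D(\Lambda)).\label{psi}
\end{align}

Let $x\in\limb{\M}$ and $y=(gx)_0$. For every $j$,
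\begin{equation}\label{dec}
y=\sum_{b=0}^{p^j-1}(1+X)^b\varphi^j\big(([p^j,b]^{-1}gx)_0\big).
\end{equation}
By (\ref{phi}), $\nu_{r/p^j}(y)\geq-C$ with $C$ independent of $g$ and $j$. Letting $j\to\infty$, we see that the coefficients of $y$ have valuation $\geq-C$. Together with $\nu_r(y)\geq-C$, this says that the $y$ form a weakly bounded subset of $D(V)$.

Conversely let $x\in S(\Lambda)$, and fix $m$. There is an integer $k$ such that each $x_j$ is congruent modulo $p^m$ to some $y_j$ with coordinates in $X^{-k}\O[[X]]$. Then $x_0\equiv\psi^jy_j$ modulo $p^m$. By (\ref{psi}), $\nu_r(\psi^jy_j)\geq-cr-2$ for $j$ large. As $m$ is arbitrary, $\nu_r(x_0)\geq-cr-2$. This bound is uniform on $S(\Lambda)$, which is stable under $P$. With the integrality of the coefficients, it shows that $x\mapsto x_0$ is a continuous map to $\M^{r/2}$ with bounded image.

2) Choose $\alpha$ of valuation $\deg D_\pi/\dim D_\pi>0$. Replacing $\varphi$ by $\alpha^{-1}\varphi$ makes $D_\pi$ weakly admissible and does not change $\M^r$. Apply (\ref{phi}) to $\alpha^{-1}\varphi$. Then (\ref{dec}) gives $\nu_{r/p^j}(y)\geq j\,\val(\alpha)-C$ for all $j$, and so $y=0$.
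\end{proof}

\subsection{The isomorphism and admissibility}\label{lattice}
Let $\pi$ be a smooth representation of $\G$ of finite length, such that the centre acts integrally on $\pi_h$. Every vector of $\pi_h$ lies in a finitely generated $\O$-module stable under $\ZZ\K$. Choose such a module $\Theta_0$ which generates $\pi_h$, and put $\Theta:=\sum_{g\in\G}g\Theta_0$. Then $\widehat\pi_h$ is the Hausdorff completion of $\pi_h$ with respect to $\Theta$. Since $\G=P\ZZ\K$, its dual is the space of bounded linear forms on $\pi_h$.

\begin{thm}\label{main}
Let $\pi$ be a non zero quotient of some $\Ind\rho$, such that the centre acts integrally on $\pi_h$. Assume that the slopes lie in $(0,h)$ and that $D_\pi$ is weakly admissible, with associated representation $V$. Then there is a $P$-equivariant isomorphism
$$\limb{D(V)}\simeq\widehat\pi_h^{\,*}.$$
It maps $S(\Lambda)$ homeomorphically, for the weak topologies, onto a lattice commensurable with the unit ball. Moreover $\widehat\pi_h$ is non zero and admissible.
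\end{thm}
\begin{proof}
The bijection is given by Prop.\ref{amice} and Prop.\ref{compare}. On the compact module $S(\Lambda)$ it is continuous for the topology of pointwise convergence on $\pi_h$. The image of $S(\Lambda)$ is $P$-stable and bounded on $\Theta_0$, hence bounded on $\Theta$. It is closed and spans $\widehat\pi_h^{\,*}$, so it is open for the norm by Baire's theorem. It is non zero by Th.\ref{colmez}.

It remains to prove that $\Theta/p$ is admissible. Put $\Theta_+:=\sum_{j\geq0}N_0\tau^j\Theta_0$. It is stable under the inverse image of the Iwahori subgroup, and $\Theta=\Theta_++w\Theta_+$ by the Cartan decomposition. So it is enough to show that the image $\overline\Theta_+$ of $\Theta_+$ in $\Theta/p$ is admissible under $N_0$.

Let $Q:={\rm Hom}(\Theta,\O)$. After scaling $\Lambda$, we have $Q\subset S(\Lambda)$. By continuity, there are $i$ and $m$ such that
$$Q':=\{x\in Q\mid x_i\in p^mD(\Lambda)\}$$
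maps $\Theta_0$ into $p\O$. Now $Q'$ is stable under $N_0$ and $\tau^{-1}$, so it maps $\Theta_+$ into $p\O$. Thus the Pontryagin dual of $\overline\Theta_+$ is a quotient of $Q/Q'$. By Th.\ref{colmez}, $x\mapsto x_i$ embeds $Q/Q'$ in a finitely generated $\O[[X]]$-module. On that module $\O[[N_0]]$ acts as $\O[[\varphi^i(X)]]$, over which $\O[[X]]$ is finite. Hence $Q/Q'$ is finitely generated over $\O[[N_0]]$.
\end{proof}

We also need the case of slope $0$. Let $Y$ be a finite dimensional unitary continuous representation of $\T$. The \emph{continuous principal series} $I(Y)$ is the continuous parabolic induction of the representation $\rho$ with $\rho^w=Y$. It is unitary and admissible. It contains, with finite codimension, the space $C_0(\Q,Y)$ of continuous functions that vanish at infinity.

\begin{lem}\label{ord}
Let $\pi=\Ind\rho$. Assume that the centre acts integrally on $\pi_h$ and that the eigenvalues of $\rho^w(\tau)$ are units. Then $\widehat\pi_h=I(Y)$, where $Y$ is the twist of $\rho^w$ by $\diag(a_1,a_2)\mapsto a_1^{h-1}$.
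\end{lem}
\begin{proof}
The representation $Y$ is unitary, and $\pi_h$ is dense in $I(Y)$. Any $f\in\pi_h$ can be written $f'+wf''$, with $f'$ and $f''$ supported on $\Z$ and of sup norm $\leq\|f\|$. Each of these is a sum $\sum_b[p^m,b]f_b$, where $f_b$ is a polynomial of degree $<h$ on $\Z$ and $\|f_b\|\leq\|f\|$. The $f_b$ lie in a fixed finite dimensional space. So every invariant semi-norm on $\pi_h$ is dominated by a multiple of the sup norm.
\end{proof}

\section{Reduction modulo $p^m$}\label{modp}

We define a version of Colmez's functor by inverting $S$. We then show that it detects the closed subrepresentations of $\G$, and deduce the irreducibility of $\widehat\pi_h$.

\subsection{Representations of Galois type}
Consider smooth $\O[P]$-modules $M$ that are killed by a power of $p$. Write $M(N)$ for the kernel of $M\to M_N$. As $N$ is divisible, it acts trivially on finite modules, and on extensions of two modules on which it acts trivially. In particular
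\begin{equation}\label{MN}
M'(N)=M(N)\quad\text{if }M(N)\subset M'\subset M.
\end{equation}

We work in the quotient of this category by the finite modules, and write $^\vee$ for Pontryagin duality. By Th.\ref{colmez} and $S(\Lambda)^N=0$, the functor $\Lambda^\vee\mapsto S(\Lambda)^\vee$ on finite Galois modules is exact, faithful, and bijective on subobjects. Considering graphs, we see that it is also full.

\begin{definit}
We say that $M$ is \emph{of finite Galois type} if it is isomorphic to some $S(\Lambda)^\vee$ modulo finite modules. We then put $\V(M):=\Lambda^\vee$. We say that $M$ is \emph{of Galois type} if it is a union of submodules $M'$ of finite Galois type. We then put $\V(M):=\varinjlim\V(M')$.
\end{definit}

Both classes are stable under subquotients and finite sums, and $\V$ is exact. We have $\V(M)=0$ if and only if $N$ acts trivially on $M$. In the finite type case, this forces $M$ to be finite. Each Galois submodule of $\V(M)$ is of the form $\V(M')$, and there is a largest such $M'\subset M$.

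Twisting by a character of $P/N=\Q^\times$ commutes with $\V$, through class field theory. Suppose that $\B$ acts on $M$. Each $\xi\in\ZZ$ is a $P$-isomorphism between $M$ and its twist by $\eta_\xi$. Fix once and for all a basis of the Galois character corresponding to each $\eta_\xi$. Then $\xi$ induces an $\O$-linear automorphism $[\xi]$ of $\V(M)$. It is functorial in $M$, and $\V(\xi M')=[\xi]\V(M')$. We refer to the elements of $\g$ and the $[\xi]$ as the \emph{operators}, and call a submodule \emph{stable} if they all preserve it.

A unitary Banach representation $\Pi$ of $\G$, with unit ball $\Pi^0$, is of (finite) Galois type if all the $\Pi^0/p^m$ are. We then put
$$\V(\Pi):=E\otimes_{\O}\varprojlim_m\V(\Pi^0/p^m).$$
By exactness this is a Banach space, whose unit ball reduces to $\V(\Pi^0/p^m)$ modulo $p^m$. One can replace $\Pi^0$ by any commensurable $P$-stable lattice. The functor $\V$ is exact on admissible representations of Galois type.

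\begin{ex}\label{ex}
1) In the situation of Th.\ref{main}, $\widehat\pi_h$ is of finite Galois type and $\V(\widehat\pi_h)=V^*$. Since $\Phi$ commutes with $\ZZ$, the operator $[\xi]$ is induced, up to a scalar, by the action of $\xi$ on $D_\pi$.

2) The dual of the unit ball of $C_0(\Q,E)$ is $\varprojlim_\psi\O[[X]]$. By Th.\ref{colmez}, 2), $I(Y)$ is of finite Galois type. We have $\V(I(Y))=V^*$, where $V$ is the abelian representation whose $(\varphi,\Gamma)$-module is obtained from $Y^*$ by extension of scalars. The operators $[\xi]$ come from the action of $\ZZ$ on $Y$.
\end{ex}

\subsection{Restriction to the Borel subgroup}

\begin{lem}\label{borel}
Let $M$ be an admissible smooth $\O[\G]$-module killed by a power of $p$, and let $W\subset M$ be a $\B$-stable submodule. Then $N$ acts trivially on $\langle\G W\rangle/W$.
\end{lem}
\begin{proof}
We first show that, if $W\ne0$, some non zero $\G$-submodule $M'$ satisfies $M'(N)\subset W$.

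Let $I_1$ be the Sylow pro-$p$ subgroup of the inverse image of the pro-$p$ Iwahori subgroup. Then $I_1=(I_1\cap\B)\bar N_1$. Take $0\ne v\in W$. For $j$ large, $\tau^jv$ is fixed by $\bar N_1$, so its $I_1$-span lies in $W$. Hence the finite module $W^{I_1}$ is non zero. It is stable under the Hecke operator $U:=\sum_{b=0}^{p-1}n(b)\tau$.

For $b\in\Z^\times$ we have $wn(b)\tau\in\B\,\bar n(p/b)$. Thus, with $\tau':=w\tau w^{-1}$,
$$wUv\equiv\tau'wv\pmod W\qquad(v\in W^{I_1}).$$
If $Uv=0$ for some $v\neq0$, then $wv\in W$. Otherwise $U$ is bijective, and any $v\in W^{I_1}$ can be written $U^jv_j$. Then $wv\equiv\tau'^jwv_j$, which is fixed by $N_{1-j}$. In both cases there is $0\neq v\in W^{I_1}$ such that $wv$ is fixed by $N$ modulo $W$. Since $\G=\B I_1\cup\B wI_1$, we can take $M':=\langle\G v\rangle$.

Now let $M'$ be the largest $\G$-submodule with $M'(N)\subset W$. Suppose that $W\not\subset M'$. The first step, applied to $M/M'$, gives $M''\supsetneq M'$ with $M''(N)\subset W+M'$. By (\ref{MN}), $M''(N)=M''(N)(N)\subset W$. This contradicts maximality. So $W\subset M'$, and the lemma follows.
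\end{proof}

\begin{prop}\label{sub}
Let $\Pi$ be admissible, unitary and of Galois type. Every closed stable subspace of $\V(\Pi)$ is $\V(\Pi')$ for some closed $\G$-subrepresentation $\Pi'$.
\end{prop}
\begin{proof}
Put $M_m:=\Pi^0/p^m$. Let $Y_m\subset\V(M_m)$ be the reduction of the unit ball of the subspace. Let $W_m\subset M_m$ be the largest $P$-submodule with $\V(W_m)=Y_m$. It is stable under $\ZZ$. By Lem.\ref{borel} and maximality, it is stable under $\G$.

By maximality again, the reduction map sends $W_{m+1}$ into $W_m$, and the inverse image of $W_{m+1}$ under $p:M_m\to M_{m+1}$ lies in $W_m$. So $\varprojlim W_m$ is closed and saturated in $\Pi^0$. It is the unit ball of a closed subrepresentation $\Pi'$. By (\ref{MN}), the maps $W_{m+1}(N)\to W_m(N)$ are surjective. The image of this unit ball in $M_m$ therefore lies between $W_m(N)$ and $W_m$, and $\V$ takes it to $Y_m$.
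\end{proof}

In a smooth representation, a vector fixed by $N$ is fixed by $n(b)\bar n(-1/b)n(b)$ for $|b|$ large. It is then fixed by $\bar N$, and by $\mu_n$ in view of (G1). Hence, for genuine representations,
\begin{equation}\label{genuine}
n\cdot M^N=0\quad\text{and}\quad\Pi^N=0\qquad\text{if }n\geq2.
\end{equation}

\begin{cor}\label{ff}
Let $n\geq2$, and let $\Pi_1$, $\Pi_2$ be admissible, unitary and of Galois type. Then ${\rm Hom}_{\G}(\Pi_1,\Pi_2)$ is the space of continuous linear maps $\V(\Pi_1)\to\V(\Pi_2)$ that commute with the operators.
\end{cor}
\begin{proof}
By (\ref{genuine}), the exact functor $\V$ kills no non zero object, so it is faithful. By Prop.\ref{sub}, the graph of such a map is $\V(\Pi')$ with $\Pi'\subset\Pi_1\oplus\Pi_2$. The projection $\Pi'\to\Pi_1$ is an isomorphism after applying $\V$, hence is an isomorphism.
\end{proof}

\subsection{Irreducibility}

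\begin{prop}\label{irr}
In the situation of Th.\ref{main}, if $\pi$ is absolutely irreducible, then $\widehat\pi_h$ is topologically absolutely irreducible.
\end{prop}
\begin{proof}
By Ex.\ref{ex}, stable subspaces of $V^*$ correspond to $\T$-stable subobjects of $D_\pi$ of degree $0$. By Prop.\ref{wa} and (G2), there are only the two trivial ones. So if $\Pi'$ is a closed subrepresentation, then $N$ acts trivially on $\Pi'$ or on $\widehat\pi_h/\Pi'$.

In the second case, the dense irreducible representation $\pi_h$ maps to $0$ in the quotient, so $\Pi'=\widehat\pi_h$. For the first case, note that a quotient of $V$ of dimension $1$ would have Hodge-Tate weight $0$ or $h$, and would give a slope $0$ or $h$. So $V$ has no non zero abelian quotient. By Th.\ref{colmez}, 3), $\widehat\pi_h$ has no non zero $N$-invariant vector, and $\Pi'=0$. The argument applies over every finite extension of $E$.
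\end{proof}

Th.\ref{A} follows from Prop.\ref{wa}, Th.\ref{main} and Prop.\ref{irr}.

\section{Invariant norms}\label{norms}

In this section $n\geq2$, $\pi$ is absolutely irreducible, and $\pi_h$ has a unitary central character. Since $\pi_h$ is irreducible, it has an invariant norm if and only if it has a non zero bounded linear form.

\subsection{A criterion for non admissibility}

\begin{lem}\label{decay}
Assume that there is a linear form $\mu\neq0$ on $\pi_h$ such that, for each $v$, the function $g\mapsto\mu(gv)$ tends to $0$ at infinity on $P$. Then $\widehat\pi_h$ is non zero and not admissible.
\end{lem}
\begin{proof}
The form $\mu$ is bounded, so $\widehat\pi_h\neq0$. Keep the notation of \S\ref{lattice}. For $\mu'\in{\rm Hom}(\Theta,\O)$, the function $g\mapsto\sup|\mu'(g\Theta_0)|$ is defined on the vertices of the tree. Let $Q_0$ be the set of $\mu'$ for which it tends to $0$ at infinity. This set is non zero and $\G$-stable. It is an $\O[[\K]]$-module, because $\K$ preserves the distance to the origin.

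If $\widehat\pi_h$ were admissible, $Q_0$ would be finitely generated over the noetherian ring $\O[[\K]]$. The convergence to $0$ would then be uniform on $Q_0$. But it is not uniform on the translates of a non zero element.
\end{proof}

\subsection{Proof of Th.\ref{B}}
1) The condition is necessary by Lem.\ref{onto}. The case $0<s<h$ is Th.\ref{A}. If one slope is $0$, Lem.\ref{model} and Lem.\ref{ord} give $\widehat\pi_h=I(Y)$ with $Y$ irreducible. This is admissible. It is irreducible by Ex.\ref{ex} and (\ref{genuine}).

\smallskip
For theta and special representations, the slope $(h\pm1/n)/2$ lies in $(0,h)$. The number $\delta$ of Prop.\ref{wa} is $\geq0$, and is $0$ exactly when $h=1$ and $p\ne2$. If $\delta=0$, then Th.\ref{main} and Prop.\ref{irr} show that $\widehat\pi_h$ is non zero, admissible and irreducible. So assume $\delta>0$ in 2) and 3).

\smallskip
2) If $\pi$ is theta, Prop.\ref{amice} and Prop.\ref{compare}, 2) show that there is no non zero bounded form.

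\smallskip
3) Let $\pi$ be special. Choose $\alpha$ of valuation $\delta$, and let $\pi'$ be the twist of $\pi|_P$ by $[a,b]\mapsto\alpha^{-\val(a)}$. Then $D_{\pi'}$ is weakly admissible. By (\ref{deg}), the slope of $\pi'$ is $h(1-{\rm rk}\,L/d)$. It lies in $(0,h)$ by (G2). By Prop.\ref{amice}, Prop.\ref{compare} and Th.\ref{colmez}, there is a form $\mu'\ne0$ on $\pi_h$ with
\begin{equation}\label{small}
|\mu'([a,b]v)|\leq C_v|\alpha|^{\val(a)}\qquad(v\in\pi_h,\ [a,b]\in P).
\end{equation}
After a translation, its restriction to $\Z$ is non zero. This restriction is tempered of order $<h$. Let $y\neq0$ be its Amice transform.

Let $\mu$ be the distribution supported on $\Z$ with Amice transform $\varphi^{m_0}(X)^hy$. It is non zero on ${\rm LPol}$, since it has order $<h$. Consider $\int_{\Z}z^j\chi(z)\mu(z)$ for $j<h$. It vanishes if $\chi|_{\Z}$ has order $\leq p^{m_0}$. For the other $\chi$, it is a linear combination of the $\int_{\Z}z^{j'}\chi(z)\mu'(z)$ with $j'\leq j$, so it lies in $L_\chi$. By Lem.\ref{kernel}, $\mu$ is a linear form on $\pi_h$.

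The vectors ${\bf 1}_{\Z}z^j\otimes u$ generate $\pi_h$ under $P$. The value of $\mu$ on $[a,b]({\bf 1}_{\Z}z^j\otimes u)$ is $0$ if $b+a\Z$ contains $\Z$ or is disjoint from it. If $b+a\Z\subset\Z$, it is $O(|\alpha|^{\val(a)})$ by (\ref{small}). So Lem.\ref{decay} applies.

\smallskip
4) The matrix coefficients of $\pi$ have compact support modulo the centre. Apply Lem.\ref{decay} to the product of a smooth linear form on $\pi$ and a linear form on ${\rm Sym}^{h-1}E^2$. \qed

\section{Representations of $\G$ and $(\varphi,\Gamma)$-modules II}\label{II}

Let $\Pi$ be as in Th.\ref{C}. We embed $\Pi$ in a Banach representation in which principal series are dense. Th.\ref{main} then gives a polynomial identity on $\V(\Pi)$, which bounds its dimension.

By a theorem of Dospinescu and Schraen (\cite{DS}), an absolutely irreducible admissible Banach representation of a $p$-adic Lie group has only scalar endomorphisms. So $\Pi$ has a central character. Let $\xi_0$ be a lift of the scalar $p^n$; it is central. After an unramified twist, we may assume that $\xi_0$ acts trivially on $\Pi$.

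\subsection{Density of principal series}

\begin{lem}\label{embed}
The representation $\Pi$ embeds isometrically in a genuine admissible unitary representation $\Omega$ with the following property. Its restriction to any small compact open subgroup $H$ is a direct summand of a finite power of $C^0(H,E)$.
\end{lem}
\begin{proof}
The group $\G/\xi_0^{\mathbb Z}$ is the amalgam of the stabilizer $K_0$ of a vertex and the stabilizer $K_1$ of an adjacent unoriented edge, along their intersection $K_{01}$. These groups are compact.

Put $Q:={\rm Hom}(\Pi^0,\O)$. For $i=0,1$, choose a surjection $f_i:Q_i\to Q$ with $Q_i$ finite free over $\O[[K_i]]$. Over $\O[[K_{01}]]$ both $Q_i$ are free, so each $f_i$ factors through the other. Hence the three maps $(f_0,0)$, $(f_0,f_1)$ and $(0,f_1)$ from $Q_0\oplus Q_1$ to $Q$ differ by automorphisms of the source.

Add to each $Q_i$ a free $\O[[K_i]]$-module, mapped to $0$, so that both sums have the same large rank over $\O[[K_{01}]]$. The two sums are then isomorphic over $\O[[K_{01}]]$, compatibly with their maps to $Q$. This defines an action of the amalgam on a finite free $\O[[K_0]]$-module which surjects equivariantly onto $Q$. Take for $\Omega$ the genuine part of the dual Banach space.
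\end{proof}

The cover splits over a neighbourhood of $1$, and any two splittings agree on a smaller neighbourhood. So we can compute with matrices in the following group, for $a$ large:
$$H:=\begin{pmatrix}1+p^{2a-1}\Z&p^a\Z\\p^a\Z&1+p^{2a-1}\Z\end{pmatrix}.$$
It has the character $\lambda(g):=\chi_0((g_{11}-1)/p^{2a})$, with values in $\mu_p\subset E$.

\begin{lem}\label{type}
An absolutely irreducible smooth representation $\pi$ of $\G$ that contains the character $\lambda$ of $H$ is a principal series.
\end{lem}
\begin{proof}
Let $v\neq0$ be a $\lambda$-eigenvector, and put $v':=e_{a-1}v$. For $b\in p^{a-1}\Z$ and $c\in p^a\Z$,
$$n(-b)\bar n(c)n(b)=\begin{pmatrix}1-bc&-b^2c\\c&1+bc\end{pmatrix}\in H.$$
Thus $\bar n(c)$ multiplies $n(b)v$ by $\chi_0(-bc/p^{2a})$. It follows that $v'$ is fixed by $\bar N_{a+1}$, and that its average over $\bar N_a$ is $v/p\neq0$. So $\tau v'$ is again a non zero $\lambda$-eigenvector.

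By induction $e_{a-j}v\neq0$ for all $j$. Hence $v$ has non zero image in $\pi_N$, and $\pi$ is not cuspidal. The elements $\diag(x,x^{-1})$ with $x\in1+p^{2a-1}\Z$ are $n$-th powers, and do not all act trivially on $\pi_N$. By (G2), $\pi$ is neither theta nor special.
\end{proof}

\subsection{A polynomial identity}
Consider the standard identity
\begin{equation}\label{PI}
\sum_{\sigma\in{\mathfrak S}_{4d}}{\rm sgn}(\sigma)\,a_{\sigma(1)}\cdots a_{\sigma(4d)}=0.
\end{equation}
We use two classical theorems (see \cite{Ro}). By the Amitsur-Levitzki theorem, (\ref{PI}) holds in the algebra of $e\times e$ matrices over a non zero commutative ring if and only if $e\leq2d$. By the Posner-Rowen theorem, a prime ring which satisfies a polynomial identity, and whose centre is a field, is finite dimensional over that field.

\begin{prop}\label{identity}
Each $\Pi^0/p^m$ is an increasing union of $\G$-submodules of finite Galois type. The algebra generated by the operators on $\V(\Pi)$ satisfies (\ref{PI}).
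\end{prop}
\begin{proof}
Call an admissible unitary representation \emph{good} if it is of finite Galois type and the algebra of operators on its $\V$ satisfies (\ref{PI}). This property passes to finite sums and to quotients. It passes to twists by unitary characters, because (\ref{PI}) is multilinear. It can be checked after a finite extension of $E$.

\smallskip
\emph{Step 1.} Let $\Ind\rho_0$ be an absolutely irreducible principal series. Assume that $(\Ind\rho_0)_h$ has a unitary central character and that the open slope $s$ lies in $[0,h/2]$. Let $\rho$ be a finite dimensional smooth representation of $\T$ whose constituents are all isomorphic to $\rho_0$. We claim that the completion of $(\Ind\rho)_h$ is good.

Let $A$ be the image of $E[\T']$ in ${\rm End}(\rho)$. It is commutative. The representation $\rho_A:=E[\T]\otimes_{E[\T']}A$ has a commuting action of $A$, for which it is free of rank $d$. Its constituents are isomorphic to $\rho_0$ by (G1), and $\rho$ is a quotient of a power of it. So it is enough to treat $\pi:=\Ind\rho_A$.

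If $s=0$, then by Lem.\ref{ord} and Ex.\ref{ex}, $\V(\widehat\pi_h)^*$ is free of rank $d$ over $A$.

If $s>0$, then $D_\pi$ is a successive extension of copies of $D_{\Ind\rho_0}$, since the Jacquet and Whittaker functors are exact. So it is weakly admissible, and Th.\ref{main} applies. By (\ref{bruhat}), $D_\pi$ is free of rank $2d$ over $A$. The comparison isomorphism ${\mathbb B}_{\rm dR}\otimes_{\Q}V\simeq{\mathbb B}_{\rm dR}\otimes_{\Q}D_\pi$ is $A$-linear. By descent, $V=\V(\widehat\pi_h)^*$ is free of rank $2d$ over $A$.

In both cases the operators are $A$-linear, by functoriality. The claim follows from the Amitsur-Levitzki theorem.

\smallskip
\emph{Step 2.} Let $\Omega$ be as in Lem.\ref{embed}, and let $W$ be an irreducible algebraic representation of ${\rm GL}_2$. The smooth vectors of ${\rm Hom}(W,\Omega)$ form an admissible representation of $\G$. Let $\pi$ be the subrepresentation generated by the $\lambda$-eigenvectors. It is admissible and finitely generated, hence of finite length. Evaluation embeds $\pi\otimes W$ in $\Omega$. We claim that the closure $\Omega_W$ of the image is good.

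Twisting by a power of the unitary character $\det\cdot|\det|$, we may assume that $W={\rm Sym}^{h-1}E^2$. By Lem.\ref{onto}, the slopes of $\pi$ are $\geq0$. Each irreducible quotient of $\pi$ contains $\lambda$. By Lem.\ref{type} and Lem.\ref{model}, it is some $\Ind\rho_0$ as in Step 1.

The contragredient of $\Ind\rho_0$ is a principal series $\Ind\rho_0'$, and it embeds in the contragredient $\check\pi$. Let $\rho'$ be the generalized eigenspace of the centre of $\T$ in $\check\pi_N$ that corresponds to $\rho_0'$. Frobenius reciprocity gives a map $\check\pi\to\bigoplus\Ind\rho'$, with one term for each isomorphism class of irreducible quotients of $\pi$. This map is non zero on each irreducible subrepresentation, so it is injective. Dually, $\pi$ is a quotient of a finite sum of representations $\Ind\rho$ as in Step 1.

Thus a good representation maps to $\Omega_W$ with dense image. The map is surjective by admissibility, and the claim follows.

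\smallskip
\emph{Step 3.} The products of $\lambda$ with polynomial functions are dense in $C^0(H,E)$. By Lem.\ref{embed}, the sum of the countably many $\Omega_W$ is dense in $\Omega$. The sum $\Omega_j$ of the first $j$ of them is closed and good. So $\Omega^0/p^m$ is the increasing union of the $\Omega_j^0/p^m$. Each of these is of finite Galois type, and (\ref{PI}) holds on its $\V$. Since $\Pi^0/p^m\subset\Omega^0/p^m$ for all $m$, the proposition follows.
\end{proof}

\subsection{Proof of Th.\ref{C}}
The space $\V(\Pi)$ is non zero by (\ref{genuine}). By Prop.\ref{sub}, it has no non trivial closed stable subspace. Let ${\mathcal A}$ be the $E$-algebra generated by the operators on it.

This algebra is prime. Indeed, if $a{\mathcal A}b=0$ and $b\ne0$, then $a$ kills the dense subspace ${\mathcal A}b\V(\Pi)$. By Cor.\ref{ff} and \cite{DS}, the commutant of ${\mathcal A}$ is $E$, and so its centre is $E$. By Prop.\ref{identity} and the Posner-Rowen theorem, ${\mathcal A}$ is finite dimensional. Hence $\V(\Pi)$ is a finite dimensional simple ${\mathcal A}$-module with commutant $E$, and ${\mathcal A}={\rm End}_E(\V(\Pi))$. By (\ref{PI}), the dimension of $V:=\V(\Pi)^*$ is at most $2d$. By Cor.\ref{ff}, $V$ and the $[\xi]$ determine $\Pi$.

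Next, $\Pi$ is of finite Galois type. Indeed, $\V(\Pi^0/p^m)$ is finite, so it equals $\V(M)$ for one of the submodules $M$ of Prop.\ref{identity}. The quotient of $\Pi^0/p^m$ by $M$ is admissible, and $N$ acts trivially on it. The inverse image of ${\rm SL}_2(\Q)$ and an open subgroup of the centre then act trivially, so this quotient is finite. Let $\Lambda\subset V$ be the lattice with $(\Lambda/p^m)^\vee=\V(\Pi^0/p^m)$.

Suppose that $V$ is abelian. Then $D(V)$ is obtained by extension of scalars from the finite dimensional space $Y^*:=E\otimes\bigcap_j\varphi^j(D(\Lambda))$ (\cite{Co1}, \S II.2). By functoriality, $\ZZ$ acts linearly on $D(\Lambda)$, commuting with $\varphi$ and $\Gamma$ up to the $\eta_\xi$. So $Y$ is a unitary representation of $\T$. By Ex.\ref{ex}, $\V(I(Y))\simeq\V(\Pi)$ compatibly with the operators. By Cor.\ref{ff}, $\Pi\simeq I(Y)$.

Suppose now that $V$ is not abelian. Its largest abelian quotient is preserved by the $[\xi]$, so it is zero. We also have $(\Pi^*)^N=0$. Indeed, the Hausdorff $N$-coinvariants of $\Pi$ are finite dimensional, because $(\Pi^0/p)_N$ is finite. If they were non zero, $\Pi$ would embed in a continuous principal series, and $V$ would be abelian.

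Put $Q_m:=(\Pi^0/p^m)^\vee$ and $Q:=\varprojlim Q_m$, so that $\Pi^*=Q[1/p]$. Let $Q_m'\subset Q_m$ be the annihilator of $(\Pi^0/p^m)^N$. It is the smallest open $P$-stable submodule, and it contains $nQ_m$ by (\ref{genuine}). The module $S(\Lambda/p^m)$ has no non zero finite $P$-submodule. So the isomorphism between $Q_m$ and $S(\Lambda/p^m)$ modulo finite modules is represented by a unique continuous map $Q_m'\to S(\Lambda/p^m)$, with finite kernel and cokernel.

By uniqueness these maps are compatible. Inverse limits of compact modules are exact, so we get a continuous $P$-equivariant map $\varprojlim Q_m'\to S(\Lambda)$ such that $N$ acts trivially on its kernel and on its cokernel. The kernel is zero because $(\Pi^*)^N=0$. The cokernel is finite by Th.\ref{colmez}, 3). Since $nQ\subset\varprojlim Q'_m\subset Q$, inverting $p$ gives
$$\Pi^*\simeq\limb{D(V)}.$$
This finishes the proof. \qed

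\end{document}
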